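\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,esint,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\RNn}{\R^{N\times n}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The singular set for quasiconvex functionals]{The size of the
singular set for minimizers of quasiconvex functionals with general growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For minimizers of strictly quasiconvex integrals with general growth we show
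that the excess decays, in the mean, like a power of the radius. Hence the
singular points at which the gradient does not vanish form a set of Hausdorff
dimension less than $n$. We also show that this dimension can be arbitrarily
close to $n$, for every growth function and for Lipschitz minimizers with
values in a fixed space. For quadratic growth the integrands in these examples
are smooth and strongly polyconvex.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the singular set of local minimizers
$u:\Omega\to\R^N$ of
\[
  \mathcal F(u):=\int_\Omega f(\nabla u)\,dx ,
\]
where $\Omega\subset\R^n$ is open and $n,N\ge2$. The growth of $f$ is measured
by an N-function $\phi$ as in Assumption~\ref{ass:phi}. Examples are $t^p$ and
$t^p\log(e+t)$ with $1<p<\infty$. The shifted functions
$\phi_a(t)\sim\phi''(a+t)t^2$ are recalled in Section~\ref{sec:not}.

Our hypotheses are those of Diening, Lengeler, Stroffolini and
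Verde~\cite{DLSV}. For some $\kappa,L>0$ and $\beta\in(0,1]$:
\begin{enumerate}[label={\bf (H\arabic*)}]
\item $f\in C^1(\RNn)\cap C^2(\RNn\setminus\{0\})$;
\item $|f(A)|\le L\phi(|A|)$ for all $A$;
\item $f$ is strictly $W^{1,\phi}$-quasiconvex: for all $A$, all balls $B$
and all $w\in C^1_0(B,\R^N)$,
\[
 \int_B f(A+\nabla w)-f(A)\,dx\ge\kappa\int_B\phi_{|A|}(|\nabla w|)\,dx;
\]
\item $|D^2f(A)|\le L\phi''(|A|)$ for $A\ne0$;
\item $|D^2f(A+Z)-D^2f(A)|\le L\phi''(|A|)\,(|Z|/|A|)^\beta$ for $A\neq0$ and
$|Z|\le\frac12|A|$.
\end{enumerate}
With $V(A):=\sqrt{\phi'(|A|)/|A|}\,A$, the excess of $u$ on a ball or cube $U$
is
\[
 \Phi(U)=\Phi(U,u):=\fint_U|V(\nabla u)-\mean{V(\nabla u)}_U|^2\,dx .
\]
The \emph{singular set} $\Sigma(u)$ consists of the points of $\Omega$ that
have no neighbourhood on which $V(\nabla u)$ is H\"older continuous. We write
$\Sigma_r$ for its open $r$-neighbourhood. Since $f$ may degenerate at the
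origin, we also need the zero set of the gradient,
\[
 \mathcal Z(u):=\Big\{x\in\Omega:\
 \lim_{r\to0}\fint_{B(x,r)}\phi(|\nabla u|)\,dy=0\Big\}.
\]
The main theorem of~\cite{DLSV}, recalled as Theorem~\ref{thm:eps} below,
implies that $\Sigma(u)\setminus\mathcal Z(u)$ is a Lebesgue null set. We
improve this as follows.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f$ satisfy {\rm(H1)--(H4)}. There are $\sigma\in(0,\frac12)$ and $c>0$,
depending only on $n,N,\kappa,L$ and the characteristics of $\phi$, such that
\begin{equation}\label{eq:main}
 \fint_B\Phi(B(x,r))\,dx\le c\,\Big(\frac rR\Big)^{2\sigma}\Phi(2B)
\end{equation}
for every local minimizer $u$, every ball $B$ of radius $R$ with
$2B\Subset\Omega$ and every $r\in(0,R]$. In particular
$V(\nabla u)\in W^{s,2}_\loc(\Omega)$ for $0<s<\sigma$. If {\rm(H5)} holds as
well, then, with $c$ depending also on $\beta$,
\begin{gather}
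 \label{eq:tube}
 \int_{\frac12B\cap\Sigma_r}\phi(|\nabla u|)\,dx
 \le c\,\Big(\frac rR\Big)^{2\sigma}\int_{2B}\phi(|\nabla u|)\,dx,\\
 \label{eq:dim}
 \dim_{\mathcal H}\big(\Sigma(u)\setminus\mathcal Z(u)\big)\le n-2\sigma .
\end{gather}
\end{theorem}

For non-degenerate integrands no points have to be excluded.

\begin{corollary}\label{cor:main}
Assume {\rm(H1)--(H5)}, that $\phi''\sim1$ on $(0,1]$, and that $f$ is
$C^{2,\beta}$ near $0$. If $u$ is a local minimizer, then every compact subset
of $\Sigma(u)$ has upper Minkowski dimension at most $n-2\sigma$.
\end{corollary}

For uniformly convex integrands with bounded second derivatives, minimizers
belong to $W^{2,2}_\loc$ and the singular set has dimension at most $n-2$. Our
second theorem shows that both statements fail under quasiconvexity, and that
$\sigma$ cannot be chosen in terms of $n$, $N$ and $\phi$ alone. Let $\D$
denote the open unit disc in $\R^2$.

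\begin{theorem}[Sharpness]\label{thm:sharp}
Let $n\ge2$, $N\ge144$, $n-2<d<n$ and $\Omega=\D\times(0,1)^{n-2}$. There are
a Lipschitz map $u:\Omega\to\R^N$ with $|\nabla u|\ge1$ a.e.\ and a relatively
closed set $S\subset\Omega$ with $\dim_{\mathcal H}S=d$ such that the
following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item $u$ is smooth on $\Omega\setminus S$, and
$\nabla u|_{\Omega\setminus S}$ has no limit at any point of $S$. Moreover
$\nabla u\notin W^{s,p}_\loc(\Omega)$ if $0<s<1\le p<\infty$ and $sp\ge n-d$.
\item For every $\phi$ as in Assumption~\ref{ass:phi} there is an integrand
$f$ satisfying {\rm(H1)--(H5)} such that $u$ minimizes $\mathcal F$ in
$u+W^{1,\phi}_0(\Omega,\R^N)$.
\item For $\phi(t)=t^2$ one can take $f\in C^\infty(\RNn)$ with $D^2f$ bounded
and $f-\eps|\cdot|^2$ polyconvex for some $\eps>0$.
\end{enumerate}
\end{theorem}

Thus $\Sigma(u)=S$ and $\mathcal Z(u)=\emptyset$. These minimizers are never
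in $W^{2,2}_\loc$, and for $d>n-1$ they are not in $W^{2,1}_\loc$. We have not
tried to optimize the number $144$, and we do not decide whether such examples
exist for small $N$. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are
proved in Section~\ref{sec:decay}, and Theorem~\ref{thm:sharp} in
Section~\ref{sec:example}.

Regularity outside a null set for quasiconvex integrals goes back to
Evans~\cite{Ev}. See \cite{AF87,CFM} for further results under power growth,
and \cite{DLSV,Irv,GK} for Orlicz growth. Kristensen and Mingione~\cite{KM}
proved that the singular set of a Lipschitz minimizer is uniformly porous, and
so has dimension less than $n$. De~Filippis, Kristensen, Mingione and
Strong~\cite{DKMS} recently removed the Lipschitz assumption by deducing
fractional differentiability from the Caccioppoli inequality. Their theorem is
the closest predecessor of Theorem~\ref{thm:main}. It treats non-degenerate
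growth of power $p\ge2$, and it allows a dependence on $(x,u)$, which we do
not consider. Theorem~\ref{thm:main} covers in addition subquadratic,
degenerate and non-power growth.

In the other direction, Guerra and Tione~\cite{GT} constructed a minimizer
$u:\R^2\to\R^6$ of a smooth strongly polyconvex integral with one singular
point. As far as we know, codimension two was the largest known size of the
singular set. The problem of either improving the bound of~\cite{KM} or
showing that it cannot be improved is recalled in the introduction
of~\cite{GT}. Theorem~\ref{thm:sharp} gives the second answer for $N\ge144$.

Let us describe the proofs. As in~\cite{DKMS}, minimality enters
\eqref{eq:main} only through the Caccioppoli inequality. The argument there
continues with Dorronsoro's estimates and the embedding
$\dot W^{1,p}\subset\dot B^1_{p,p}$, which needs $p\ge2$. We replace the
excess by an equivalent quantity, the defect in Jensen's inequality for
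$\phi(|\cdot|)$. This defect splits exactly when a cube is subdivided, so
Widman's hole filling~\cite{Wid} can be carried out between two scales, for
any $\phi$.

For Theorem~\ref{thm:sharp} we follow~\cite{GT} in looking for an integrand
with a well on a compact set $K$ containing the range of $\nabla u$. The use
of quadratic null Lagrangians that are positive on differences of points of
$K$ goes back to \v Sver\'ak and Yan~\cite{SY}. The new part is the
construction of $K$. We glue the holes of a perforated disc to its outer
boundary by dilations. An additional variable records the holes that have been
entered, as in Smale's horseshoe~\cite{Sm}, and makes the glued space a
manifold. This manifold carries a vector field of positive divergence that is
compatible with the dilations. All the null Lagrangians we need come from this
field and from local holomorphic maps.

\section{Notation and preliminary results}\label{sec:not}

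Constants $c,C$ may change at each occurrence, and $a\sim b$ means
$c^{-1}a\le b\le ca$. We write $\mean{w}_U=\fint_Uw\,dx$ for mean values,
$\lambda B$ for the concentric dilate of a ball, and
$Q(x,r):=x+(-\frac r2,\frac r2)^n$. A local minimizer is a map
$u\in W^{1,\phi}_\loc(\Omega,\R^N)$ with
$\int_Bf(\nabla u)\,dx\le\int_Bf(\nabla u+\nabla w)\,dx$ for all balls
$B\Subset\Omega$ and all $w\in W^{1,\phi}_0(B,\R^N)$.

\begin{assumption}\label{ass:phi}
The function $\phi\in C^1[0,\infty)\cap C^2(0,\infty)$ is convex, with
$\phi(0)=\phi'(0)=0$, $\phi'(t)>0$ for $t>0$ and $\phi'(t)\to\infty$ as
$t\to\infty$. Moreover $\phi'(t)\sim t\phi''(t)$ for $t>0$. The constants in
this equivalence are the \emph{characteristics} of $\phi$.
\end{assumption}

For $a\ge0$ let $\phi_a(t):=\int_0^t\phi'(a+s)\frac{s}{a+s}\,ds$. We use the
following facts from \cite{DE} and \cite[Section~2]{DLSV}, where the constants
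depend only on the characteristics. We have $\phi(t)\sim t^2\phi''(t)$, the
$\Delta_2$-condition $\phi_a(2t)\le c\,\phi_a(t)$ holds uniformly in $a$, and
the convex function $F(Y):=\phi(|Y|)$ satisfies $F\sim|V|^2$ and
\begin{equation}\label{eq:hammer}
 (DF(Y)-DF(A))(Y-A)\sim|V(Y)-V(A)|^2\sim\phi_{|A|}(|Y-A|).
\end{equation}
Integration along the segment from $A$ to $Y$ gives
\begin{equation}\label{eq:breg}
 \mathcal B(Y,A):=F(Y)-F(A)-DF(A)(Y-A)\sim\phi_{|A|}(|Y-A|),
\end{equation}
since $\int_0^1\phi_a(st)\frac{ds}s\sim\phi_a(t)$ by convexity and $\Delta_2$.

\begin{lemma}\label{lem:jensen}
Let $\mu$ be a probability measure on $\RNn$ with $\int F\,d\mu<\infty$ and
barycentre $A$, and let $\bar V:=\int V\,d\mu$. Then
\[
 \int F\,d\mu-F(A)\sim\int\phi_{|A|}(|Y-A|)\,d\mu(Y)
 \sim\int|V-\bar V|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
For every matrix $A'$ we have
\[
 \int\mathcal B(Y,A')\,d\mu(Y)=\int F\,d\mu-F(A)+\mathcal B(A,A').
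\]
The choice $A'=A$ gives the first equivalence. The third quantity is at most
$\int|V-V(A)|^2d\mu$, which is comparable to the second. Finally, $V$ is onto,
so we may choose $A'$ with $V(A')=\bar V$. As $\mathcal B\ge0$, this bounds
the first quantity by a multiple of the third.
\end{proof}

We will often use that
\begin{equation}\label{eq:mono}
 |U|\,\Phi(U)\le|U'|\,\Phi(U')\qquad\text{for }U\subset U'.
\end{equation}
We quote two results on minimizers. The constants in both are independent of
$u$ and of the ball.

\begin{theorem}[Caccioppoli inequality, {\cite[Section~3]{DLSV}}]
\label{thm:cacc}
Assume {\rm(H1)--(H4)}. Let $u$ be a local minimizer, $B$ a ball of radius $R$
with $2B\Subset\Omega$, and $q$ an affine map with $\nabla q=A$. Then
\[
 \int_B\phi_{|A|}(|\nabla u-A|)\,dx
 \le c\int_{2B}\phi_{|A|}\Big(\frac{|u-q|}R\Big)\,dx,
\]
where $c$ depends only on $n,N,\kappa,L$ and the characteristics of $\phi$.
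\end{theorem}

Although (H5) is a standing assumption in~\cite{DLSV}, it is not needed here.
The only bound on $Df$ used in the proof is
$|Df(Y)-Df(A)|\le c\,\phi_{|A|}'(|Y-A|)$, which follows from (H4).

\begin{theorem}[{\cite[Main theorem]{DLSV}}]\label{thm:eps}
Assume {\rm(H1)--(H5)} and let $\gamma\in(0,1)$. There is $\delta>0$ with the
following property. If $u$ is a local minimizer, $B(z,r)\Subset\Omega$ and
$\Phi(B(z,r))\le\delta\fint_{B(z,r)}|V(\nabla u)|^2\,dx$, then $V(\nabla u)$
is $\gamma$-H\"older continuous near $z$.
\end{theorem}

Taking $\gamma=\frac12$ we obtain, under (H1)--(H5),
\begin{equation}\label{eq:sing}
 \fint_{B(z,r)}\phi(|\nabla u|)\,dx\le c\,\Phi(B(z,r))
 \qquad\text{if }z\in\Sigma(u),\ B(z,r)\Subset\Omega .
\end{equation}

\section{Caccioppoli estimate with averaged gradients}\label{sec:cacc}

Up to a small error, the right-hand side of the Caccioppoli inequality only
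sees finitely many averages of the gradient.

\begin{lemma}\label{lem:poin}
Let $\psi=\phi_a$ with $a\ge0$, let $k\ge2$ be an integer and $m:=k^{n+2}$.
Divide a cube $Q$ of side $r$ into $m^n$ congruent cubes $Q_i$. Then for
$w\in W^{1,\psi}(Q,\R^N)$
\[
 \fint_Q\psi\Big(\frac{|w-\mean w_Q|}r\Big)dx
 \le\frac ck\fint_Q\psi(|\nabla w|)\,dx
 +\frac{c_k}{m^n}\sum_i\psi(|\mean{\nabla w}_{Q_i}|).
\]
Here $c$ depends only on $n,N$ and the characteristics of $\phi$, and $c_k$
also on $k$.
\end{lemma}

\begin{proof}
By scaling let $r=1$. Divide $Q$ into $k^n$ cubes $P$ of side $1/k$. Each of
them is a union of cubes $Q_i$. The estimate
$|w(x)-\mean w_P|\le c\int_P|x-y|^{1-n}|\nabla w(y)|\,dy$, Jensen's
inequality, convexity and $\Delta_2$ give
\begin{equation}\label{eq:small}
 \int_P\psi(|w-\mean w_P|)\,dx\le\frac ck\int_P\psi(|\nabla w|)\,dx .
\end{equation}
For neighbouring cubes $P$ and $P'=P+e_l/k$ we have
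\[
 \mean w_{P'}-\mean w_P=k^n\int_P\int_0^{1/k}\partial_lw(x+se_l)\,ds\,dx
 =k^n\int_{P\cup P'}b\,\partial_lw\,dx,
\]
where $b$ is a $1$-Lipschitz tent function of $x_l$ with $0\le b\le1/k$. On
each $Q_i\subset P\cup P'$ the function $b$ differs from a constant by at most
$1/m$. So, with $\Xi:=m^{-n}\sum_i|\mean{\nabla w}_{Q_i}|$,
\[
 |\mean w_{P'}-\mean w_P|\le k^{n-1}\Xi+\frac{k^n}m\int_Q|\nabla w|\,dx .
\]
Any two cubes $P$ are joined by at most $nk$ such steps. Hence
\[
 |\mean w_P-\mean w_Q|\le nk^n\,\Xi+\frac nk\int_Q|\nabla w|\,dx .
\]
Apply $\psi$, use $\Delta_2$, convexity and Jensen's inequality, and combine
the result with~\eqref{eq:small}.
\end{proof}

For a cube $Q=Q(x,r)\Subset\Omega$ we define
\[
 E(Q)=E(x,r):=\fint_QF(\nabla u)\,dy-F(\mean{\nabla u}_Q).
\]
Lemma~\ref{lem:jensen} shows that $E(Q)\sim\Phi(Q)$. Divide $Q$ into $l^n$
congruent cubes $Q_i$, and put $A=\mean{\nabla u}_Q$ and
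$A_i=\mean{\nabla u}_{Q_i}$. The same lemma gives
\begin{equation}\label{eq:split}
 \begin{aligned}
 E(Q)-\frac1{l^n}\sum_iE(Q_i)&=\frac1{l^n}\sum_iF(A_i)-F(A)\\
 &\sim\frac1{l^n}\sum_i\phi_{|A|}(|A_i-A|)\ \ge0 .
 \end{aligned}
\end{equation}

\begin{proposition}\label{pro:step}
Assume {\rm(H1)--(H4)}. There are an integer $m\ge4$, a number
$\lambda\in[\frac12,1)$, finitely many points $h_i\in Q(0,1)$ and weights
$p_i\ge0$ with $\sum_ip_i=1$, all depending only on $n,N,\kappa,L$ and the
characteristics of $\phi$, such that every local minimizer satisfies
\begin{equation}\label{eq:step}
 \sum_ip_i\,E\Big(x+rh_i,\frac rm\Big)\le\lambda\,E(x,r)
 \qquad\text{whenever }Q(x,r)\Subset\Omega .
\end{equation}
\end{proposition}

\begin{proof}
Let $Q=Q(x,r)$, $Q'=Q(x,\frac r{2n})$, $A=\mean{\nabla u}_Q$ and
$w(y)=u(y)-Ay$. Since $Q'\subset B(x,\frac r4)$ and $B(x,\frac r2)\subset Q$,
\eqref{eq:hammer} and Theorem~\ref{thm:cacc} give
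\[
 E(Q')\le c\fint_{Q'}|V(\nabla u)-V(A)|^2\,dy
 \le c\fint_Q\phi_{|A|}\Big(\frac{|w-\mean w_Q|}r\Big)dy .
\]
By Lemma~\ref{lem:poin}, Lemma~\ref{lem:jensen} and~\eqref{eq:split},
\[
 E(Q')\le\frac ckE(Q)+C_k\Big(E(Q)-\frac1{m^n}\sum_iE(Q_i)\Big).
\]
Fix a multiple $k$ of $2n$ with $c/k\le\frac12$. Then $Q'$ can be divided into
cubes $Q'_j$ of side $r/m$, and by~\eqref{eq:split} the average of the
$E(Q_j')$ is at most $E(Q')$. Therefore
\[
 \Big(\frac{2n}m\Big)^n\sum_jE(Q'_j)+\frac{C_k}{m^n}\sum_iE(Q_i)
 \le\big(C_k+\tfrac12\big)E(Q).
\]
The coefficients on the left add up to $C_k+1$. Dividing by this number we
get~\eqref{eq:step} with $\lambda=(C_k+\frac12)/(C_k+1)$.
\end{proof}

\section{Excess decay in the mean}\label{sec:decay}

The translations in~\eqref{eq:step} disappear, up to a lower order term, when
we integrate in $x$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling let $B=B(0,1)$. Define $\sigma\in(0,\frac14]$ by
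$m^{-2\sigma}=\lambda$, and let $r_0:=\frac1{4n}$. We bound $E(x,r)$ by
$c\fint_{Q(x,r)}|V(\nabla u)-\mean{V(\nabla u)}_{2B}|^2dy$ and use Fubini's
theorem to get
\begin{equation}\label{eq:apriori}
 \int_{\frac32B}E(x,r)\,dx\le c\,\Phi(2B)\qquad\text{for }r\le r_0 .
\end{equation}
Take a $4$-Lipschitz function $\eta$ with $1_B\le\eta\le1_{\frac54B}$ and put
$I(r):=\int\eta(x)E(x,r)\,dx$. For $r\le r_0$, \eqref{eq:apriori} yields
\begin{align*}
 \int\eta(x)E\Big(x+rh_i,\frac rm\Big)dx
 &=\int\eta(x-rh_i)E\Big(x,\frac rm\Big)dx\\
 &\ge I\Big(\frac rm\Big)-c\,r\,\Phi(2B).
\end{align*}
Thus Proposition~\ref{pro:step} gives $I(r/m)\le\lambda I(r)+cr\Phi(2B)$.
Since $\lambda m\ge2$, iteration leads to
\[
 I(r_0m^{-j})\le\lambda^jI(r_0)+c\sum_{l<j}\lambda^{j-1-l}m^{-l}\,\Phi(2B)
 \le c\,m^{-2\sigma j}\,\Phi(2B).
\]
If $r_0m^{-j-1}<2r\le r_0m^{-j}$, then $\Phi(B(x,r))\le cE(x,r_0m^{-j})$
by~\eqref{eq:mono}, and \eqref{eq:main} follows. For $r>r_0/2$ it follows
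directly from~\eqref{eq:mono}.

Write $g=V(\nabla u)$. The identity
$2\Phi(U)=\fint_U\fint_U|g(y)-g(z)|^2\,dy\,dz$, Fubini's theorem
and~\eqref{eq:main} give
\[
 \int_{\frac12B}\int_{B(y,r/2)}|g(y)-g(z)|^2\,dz\,dy
 \le c\,r^{n+2\sigma}\Phi(2B).
\]
Multiplying by $r^{-n-2s}$ and summing over dyadic $r$, we find
$g\in W^{s,2}(\frac12B)$ for $s<\sigma$.

Now assume (H5). It suffices to prove~\eqref{eq:tube} for $r<\frac15$. For
$x\in B\cap\Sigma_{2r}$ there is $z\in\Sigma(u)$ with
$B(x,r)\subset B(z,3r)\subset B(x,5r)$. By \eqref{eq:sing} and
\eqref{eq:mono},
\[
 \fint_{B(x,r)}\phi(|\nabla u|)\,dy\le c\,\Phi(B(x,5r)).
\]
Integrate this over $B\cap\Sigma_{2r}$. That set contains $B(y,r)$ for every
$y\in\frac12B\cap\Sigma_r$, so Fubini's theorem and~\eqref{eq:main}
give~\eqref{eq:tube}.

Finally, for $j\ge1$ let $r_j=2^{-j}$ and
$G_j:=\{x\in\frac12B:\Phi(B(x,r_j))\ge1/j\}$. By \eqref{eq:sing} and
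\eqref{eq:mono}, each point of $\frac12B\cap\Sigma(u)\setminus\mathcal Z(u)$
belongs to infinitely many $G_j$. On the $r_j$-neighbourhood of $G_j$ we have
$\Phi(B(\cdot,2r_j))\ge2^{-n}/j$. By~\eqref{eq:main} this neighbourhood has
measure at most $Cjr_j^{2\sigma}$, so $G_j$ is covered by
$Cjr_j^{2\sigma-n}$ balls of radius $2r_j$. The series
$\sum_jjr_j^{2\sigma-n+d}$ converges for every $d>n-2\sigma$, which
proves~\eqref{eq:dim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Fix a matrix $A_0$ with $|A_0|=1$. The map $\tilde u(x)=u(x)+A_0x$ is a local
minimizer for $\tilde f(Y)=f(Y-A_0)-f(-A_0)-Df(-A_0)Y$. We now have
$\phi''(t)\sim\phi''(1+t)$, and so $\phi_{|Y|}\sim\phi_{|Y-A_0|}$. Hence
$\tilde f$ satisfies (H1)--(H4) with new constants. It also satisfies (H5).
For $|A|\le4$ this follows from $f\in C^{2,\beta}_\loc$. For $|A|>4$ it
follows from (H5) for $f$ if $|Z|\le|A|/4$, and from (H4) otherwise.

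By~\eqref{eq:hammer} we have $|V(Y+A_0)-V(Y'+A_0)|\sim|V(Y)-V(Y')|$. Thus
$\Sigma(\tilde u)=\Sigma(u)$ and $\Phi(\cdot,\tilde u)\sim\Phi(\cdot,u)$. Add
\eqref{eq:sing} for $u$ and for $\tilde u$, and use
$\phi(|\nabla u|)+\phi(|\nabla\tilde u|)\ge\phi(\frac12)$. This gives
$\Phi(B(z,r),u)\ge c>0$ for $z\in\Sigma(u)$. Therefore
$\Phi(B(x,2r),u)\ge2^{-n}c$ on $B\cap\Sigma_r$ for small $r$, and
\eqref{eq:main} yields $|B\cap\Sigma_r|\le Cr^{2\sigma}$.
\end{proof}

\section{Integrands with a prescribed well}\label{sec:well}

Let $\mathcal N$ be the linear span of the $2\times2$ minors on $\RNn$, and
let $\mathcal P$ be the span of $\mathcal N$ and the affine functions. The
space $\mathcal P$ is invariant under translations. For $\omega\in\mathcal N$
and compactly supported Lipschitz $w$ we have $\int\omega(\nabla w)\,dx=0$. A
finite-valued supremum of elements of $\mathcal P$ is polyconvex, hence
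quasiconvex. We refer to~\cite{Dac} for these notions.

\begin{definition}
A compact set $K\subset\RNn$ is \emph{rigid} if the following two conditions
hold.
\begin{enumerate}[label={\bf (R\arabic*)}]
\item There are a smooth embedded submanifold $\mathcal M\supset K$ without
boundary and a finite set $\mathcal N_0\subset\mathcal N$ such that for each
$A\in K$ some $\omega\in\mathcal N_0$ satisfies $\omega(Y-A)\ge|Y-A|^2$ for
all $Y\in\mathcal M$.
\item If $\nu$ is a probability measure on $K$ with barycentre $\bar\nu$, and
$\int\omega\,d\nu=\omega(\bar\nu)$ for all $\omega\in\mathcal N$, then $\nu$
is a Dirac mass.
\end{enumerate}
\end{definition}

Since $\omega$ is a quadratic form, the identity in (R2) is equivalent to
\begin{equation}\label{eq:double}
 \iint\omega(Y-Y')\,d\nu(Y)\,d\nu(Y')=0 .
\end{equation}
Rigidity is therefore preserved by translations, and also by adding zero rows
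and columns. The aim of this section is the following result.

\begin{theorem}\label{thm:well}
Let $K\subset\{Y:Y_{11}>1\}$ be rigid and let $\phi$ satisfy
Assumption~\ref{ass:phi}. Then there are an integrand $f$ with
{\rm(H1)--(H5)} and an affine function $\ell$ such that $f+\ell\ge0$ on $\RNn$
and $f+\ell=0$ on $K$. For $\phi(t)=t^2$ the integrand can be chosen as in
Theorem~\ref{thm:sharp}\,{\rm(c)}.
\end{theorem}

We prove it after two lemmas. The first adapts an argument of
\cite[Section~3]{GT}, where $K$ is itself a compact manifold.

\begin{lemma}\label{lem:support}
Assume {\rm(R1)}. There are $\Lambda>0$ and a bounded open set $U\supset K$
such that $g:=\Lambda\dist^2(\cdot,\mathcal M)$ is smooth near $\overline U$,
and for every $X\in U$ there is $\omega_X\in\mathcal N_0$ with
\[
 g(Y)\ge g(X)+Dg(X)(Y-X)-\omega_X(Y-X)+\tfrac14|Y-X|^2
 \quad\text{for all }Y .
\]
\end{lemma}

\begin{proof}
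Fix $A\in K$ and its form $\omega$. The quadratic form $q=\omega-|\cdot|^2$ is
nonnegative on $\overline{\mathcal M}-A$. Given $Y$, let $Y'$ be a nearest
point of $\overline{\mathcal M}$ and let $e=|Y-Y'|$. Then
\[
 q(Y-A)\ge q(Y-A)-q(Y'-A)\ge-c\,e\,(|Y-A|+e).
\]
By Young's inequality there is $\Lambda$, depending only on $\mathcal N_0$,
with
\begin{equation}\label{eq:atA}
 g(Y)+\omega(Y-A)\ge\tfrac12|Y-A|^2\qquad\text{for all }Y .
\end{equation}
The function $g$ is smooth near $A$, with $g(A)=0$ and $Dg(A)=0$. So
\eqref{eq:atA} gives $\frac12D^2g(A)+\omega\ge\frac12|\cdot|^2$ as quadratic
forms. Hence $\frac12D^2g+\omega\ge\frac14|\cdot|^2$ on a closed ball of some
radius $r>0$ around $A$. Put
\[
 \Delta(X,Y):=g(Y)-g(X)-Dg(X)(Y-X)+\omega(Y-X)-\tfrac14|Y-X|^2 ,
\]
and let $|X-A|<r$. If $|Y-A|<r$, then $\Delta(X,Y)\ge0$ by Taylor's formula.
If $|Y-A|\ge r$, we compare with $\Delta(A,Y)$ and use~\eqref{eq:atA} to get
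\[
 \Delta(X,Y)\ge\tfrac14|Y-A|^2-c\,|X-A|\,(1+|Y-A|).
\]
This is nonnegative for $X$ in a smaller ball around $A$, independent of $Y$.
Finitely many such balls cover $K$, and we let $U$ be their union.
\end{proof}

Minors grow too fast for subquadratic $\phi$. We lower the growth by Lipschitz
truncation, an idea due to Zhang~\cite{Zh}.

\begin{lemma}\label{lem:linear}
Let $H$ be the supremum of a bounded subset of $\mathcal P$ and let $R\ge1$.
There is a quasiconvex function $\widehat H$ with $\widehat H(Y)=H(Y)$ for
$|Y|\le R$ and $\widehat H(Y)\le C(1+|Y|)$ for all $Y$.
\end{lemma}

\begin{proof}
For large $\Lambda$ there is a continuous function $h$ with $h=H$ for
$|Y|\le R$, $h\ge H$ for $|Y|\le2R$ and $h(Y)=\Lambda|Y|$ for $|Y|\ge2R$. It
is bounded below. So, by Dacorogna's formula \cite[Chapter~6]{Dac},
\[
 \widehat H(A):=\inf\Big\{\fint_{B}h(A+\nabla w)\,dx:\
 w\in W^{1,\infty}_0(B,\R^N)\Big\},\qquad B=B(0,1),
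\]
is quasiconvex, and $\widehat H\le h$. It remains to show that
$\widehat H(A)\ge H(A)$ for $|A|\le R$ if $\Lambda$ is large.

In the closure of the given subset of $\mathcal P$ there is $P\le H$ with
$P(A)=H(A)$. Write $P(A+Z)=H(A)+l(Z)+\omega(Z)$ with $l$ linear and
$\omega\in\mathcal N$. Their coefficients are bounded independently of $A$.
Extend $w$ by zero, and put
\[
 \mathcal S:=\{|A+\nabla w|>2R\},\qquad
 J:=\int_{\mathcal S}|A+\nabla w|\,dx .
\]
Then $\{|\nabla w|>3R\}\subset\mathcal S$ and
$\int_{\mathcal S}(1+|\nabla w|)\,dx\le2J$. Restrict $w$ to the set where the
maximal function of $|\nabla w|$ is at most $6R$, and take a Lipschitz
extension. This standard truncation \cite{AF84,Zh} gives a compactly supported
$\tilde w$ with
\[
 |\nabla\tilde w|\le cR,\qquad
 |\{\tilde w\ne w\}|\le\frac cR\int_{\{|\nabla w|>3R\}}|\nabla w|\,dx\le cJ .
\]
The functions $1_{B\setminus\mathcal S}\,\omega(\nabla w)$ and
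$\omega(\nabla\tilde w)$ are bounded by $CR^2$ and agree a.e.\ outside
$\mathcal S\cup\{\tilde w\ne w\}$. The second has integral zero. Hence
$|\int_{B\setminus\mathcal S}\omega(\nabla w)\,dx|\le CJ$. Using also
$\int_Bl(\nabla w)\,dx=0$, we get
\[
 \int_Bh(A+\nabla w)\,dx
 \ge\int_{B\setminus\mathcal S}P(A+\nabla w)\,dx+\Lambda J
 \ge|B|\,H(A)+(\Lambda-C)J ,
\]
with $C$ independent of $\Lambda$, $A$ and $w$. Take $\Lambda\ge C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:well}]
We may replace $\phi(t)$ by $\int\phi(st)\vartheta(s)\,ds$, where
$\vartheta\in C^\infty_0(1,2)$ is a probability density. This changes $\phi$,
$\phi'$, $\phi''$ and $\phi_a$ only by factors bounded above and below. So we
may assume that $F=\phi(|\cdot|)$ is smooth away from $0$, with
\begin{equation}\label{eq:symbol}
 |D^kF(Y)|\le c\,\phi(|Y|)\,|Y|^{-k}\qquad\text{for }Y\ne0,\ 0\le k\le3 .
\end{equation}
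Note that $D^2F$ is positive definite away from $0$.

\emph{Step 1: a polyconvex function.} Take $g$ and $U$ from
Lemma~\ref{lem:support}. Shrink $U$ so that $0\notin\overline U$, and fix
$R\ge1$ with $\overline U\subset\{|Y|<R\}$. By~\eqref{eq:breg} there is
$\eps>0$ with $\eps\mathcal B(Y,X)\le\frac14|Y-X|^2$ for $X,Y\in U$. The
functions
\[
 P_X(Y):=(g-\eps F)(X)+D(g-\eps F)(X)(Y-X)-\omega_X(Y-X),\qquad X\in U,
\]
form a bounded subset of $\mathcal P$. Lemma~\ref{lem:support} shows that
$\sup_XP_X=g-\eps F$ on $U$.

Let $\mu(Y)$ be the vector of all entries and all $2\times2$ minors of $Y$. If
$Y\notin K$, then by (R2) the point $\mu(Y)$ lies outside the convex hull of
$\mu(K)$, which is compact. So some element of $\mathcal P$ is negative on $K$
and positive at $Y$. By compactness there are $P_1,\dots,P_k\in\mathcal P$,
negative on $K$, with $\max_iP_i>0$ on $\{|Y|\le R\}\setminus U$. After
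multiplication by a large constant, $P_i<-\eps F$ on $K$. Then
\[
 H_0:=\max\{\sup\nolimits_XP_X,\,P_1,\dots,P_k\}
\]
equals $g-\eps F$ near $K$, and $H_0+\eps F\ge0$ on $\{|Y|\le R\}$. Let
$\ell(Y):=\Lambda_1(1-Y_{11})$, with $\Lambda_1>0$ so large that $\ell<H_0$ on
$K$ and $\ell(0)>H_0(0)$. Put $H:=\max\{H_0,\ell\}$.

\emph{Step 2: growth at infinity.} With $\widehat H$ from
Lemma~\ref{lem:linear} let
\[
 G(Y):=\max\{\widehat H(Y),\,\Lambda_2(|Y|-R)\}.
\]
This function is quasiconvex, and $G+\eps F\ge0$ everywhere. If $\Lambda_2$ is
large, then $G=g-\eps F$ on an open set $U'$ with $K\subset U'\subset U$,
$G=\ell$ near $0$, and $G(Y)=\Lambda_2(|Y|-R)$ for large $|Y|$.

\emph{Step 3: smoothing.} Let $G_\delta$ be the mollification of $G$ at scale
$\delta$ by a product of even one-dimensional mollifiers. It is quasiconvex.
Since $G$ is convex in each entry separately, $G_\delta\ge G$. Choose
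$\chi\in C^\infty_0(U')$ with $0\le\chi\le1$ and $\chi=1$ on $K$, and define
\[
 f:=G_\delta+\chi\,(G-G_\delta)+\eps F-\ell .
\]
Then $f+\ell\ge G+\eps F\ge0$, and $f+\ell=g=0$ on $K$.

As $\delta\to0$ we have $\chi(G-G_\delta)\to0$ in $C^2$. Hence
$\chi(G-G_\delta)+\frac\eps2F$ is convex for small $\delta$, and
$f-\frac\eps2F$ is quasiconvex. Together with~\eqref{eq:breg} this gives (H3).
For small $\delta$ we have $f=\eps F$ near $0$, and $f$ is smooth away from
$0$, which gives (H1). For large $|Y|$ and $k\le3$,
\[
 |D^k(f-\eps F)(Y)|\le C|Y|^{1-k}\le C\phi(|Y|)|Y|^{-k}.
\]
So $f$ satisfies~\eqref{eq:symbol} in place of $F$. The cases $k=0,2,3$ give
(H2), (H4) and (H5).

If $\phi(t)=t^2$, then $F$ is a multiple of $|\cdot|^2$, and in Step~2 we take
instead $G(Y)=\max\{H(Y),\Lambda_2(|Y|^2-R^2)\}$. Then $G$, $G_\delta$ and
$f-\frac\eps2F$ are polyconvex. Moreover $f$ is smooth, equals $\eps F$ near
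$0$, and is a quadratic polynomial outside a ball. So $D^2f$ is bounded and
(H1)--(H5) hold again.
\end{proof}

\section{Self-similar minimizers}\label{sec:example}

It remains to find a map of two variables that is singular on a large set and
whose gradient lies in a rigid set.

Let $d_0:=d-(n-2)\in(0,2)$. Choose an integer $k$ with
$\rho:=k^{-2/d_0}<\frac1{2k}$. Divide $(-\frac12,\frac12)^2$ into $m=k^2$
congruent squares with centres $x_i$, and let $S_i(y):=x_i+\rho y$. The closed
discs $S_i\overline\D$ are disjoint subsets of $\D$. Since $m\rho^{d_0}=1$,
the Cantor set $\Gamma=\bigcup_iS_i\Gamma$ has Hausdorff dimension $d_0$,
see~\cite{Hut}. Write $\D_r=r\D$, and fix $\eps>0$ such that the discs
$S_i\overline\D_{1+\eps}$ are disjoint and contained in $\D_{1-\eps}$. Put
\[
 \Pi:=\D\setminus\bigcup_iS_i\overline\D,\qquad
 O:=\{y:1-\eps<|y|<1+\eps\}.
\]
Let $I=(0,1)$, and let $T_1,\dots,T_m$ be increasing affine maps of $\R$ such
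that the intervals $T_i\overline I$ are disjoint and contained in $I$. Put
$J:=\bigcup_iT_iI$, and let $\Theta=\bigcup_iT_i\Theta\subset J$ be the Cantor
set of these maps.

We glue the two open sets $U_1:=\Pi\times I$ and $U_2:=O\times J$ by the map
\[
 \tau(y,T_it):=
 \begin{cases}
  (y,T_it)&\text{if }|y|<1,\\
  (S_iy,t)&\text{if }|y|>1,
 \end{cases}
 \qquad y\in O,\ t\in I .
\]
This is a diffeomorphism of $U_2\cap\{|y|\ne1\}$ onto an open subset of $U_1$.
Its graph is closed in $U_2\times U_1$, because $\tau$ leaves every compact
subset of $U_1$ as $|y|\to1$. The result is therefore a smooth Hausdorff
$3$-manifold $M$ with charts $U_1$ and $U_2$.

Let $M_*\subset M$ be the union of $\Pi\times\Theta\subset U_1$ and
$O\times\Theta\subset U_2$. For $t\in I$ we have $T_it\in\Theta$ if and only
if $t\in\Theta$, so these two sets correspond under $\tau$. It follows that
$M_*$ is already the union of $\Pi'\times\Theta$ and $O'\times\Theta$, where
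\[
 \Pi':=\overline\D_{1-\eps/2}\setminus\bigcup_iS_i\D_{1+\eps/2},\qquad
 O':=\{y:1-\tfrac\eps2\le|y|\le1+\tfrac\eps2\}.
\]
In particular $M_*$ is compact.

\begin{definition}
A \emph{potential} $v$ is a pair of smooth, possibly vector-valued functions
$v_1$ on $U_1$ and $v_2$ on $U_2$ such that
\begin{equation}\label{eq:pot}
 v_1\circ\tau=v_2\ \text{ for }|y|<1,\qquad
 v_1\circ\tau=\rho\,v_2\ \text{ for }|y|>1 .
\end{equation}
\end{definition}

On potentials, $\nabla$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\dv$ act
only in the variable $y\in\R^2$. By~\eqref{eq:pot} we have
$(\nabla v_1)\circ\tau=\nabla v_2$. So $\nabla v$ is a well defined smooth
function on $M$. Potentials can be multiplied by smooth functions on $M$, and
a smooth function with compact support in one chart extends by zero to a
potential.

\begin{lemma}\label{lem:unfold}
Let $v$ be a potential such that $\nabla v$ is injective on $M_*$. There is a
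Lipschitz map $u$ on $\D$, smooth on $\D\setminus\Gamma$, with
$\nabla u\in\nabla v(M_*)$ on $\D\setminus\Gamma$. Its gradient has no limit
at any point of $\Gamma$, and $\nabla u\notin W^{s,p}_\loc(\D)$ if
$0<s<1\le p<\infty$ and $sp\ge2-d_0$.
\end{lemma}

\begin{proof}
For finite words $\alpha$ in the letters $1,\dots,m$, of length $|\alpha|$,
define $S_{\alpha i}:=S_\alpha\circ S_i$ and $t_{\alpha i}:=T_it_\alpha$,
starting from $S_\emptyset=\mathrm{id}$ and any $t_\emptyset\in\Theta$. The
set $\D\setminus\Gamma$ is the disjoint union of the sets $S_\alpha\Pi$ and
the circles $S_{\alpha i}\partial\D$. Put $u=0$ on $\Gamma$ and
\begin{align*}
 u(S_\alpha y)&:=\rho^{|\alpha|}\,v_1(y,t_\alpha)&&\text{for }y\in\Pi,\\
 u(S_{\alpha i}y)&:=\rho^{|\alpha|+1}v_2(y,t_{\alpha i})&&\text{for }|y|=1 .
\end{align*}
By~\eqref{eq:pot} the second formula is valid for all $y\in O$. Indeed, this
is clear for $|y|<1$, and for $|y|>1$ we have
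\[
 u(S_{\alpha i}y)=\rho^{|\alpha|}v_1(S_iy,t_\alpha)
 =\rho^{|\alpha|+1}v_2(y,T_it_\alpha).
\]
Thus $u$ is smooth on $\D\setminus\Gamma$, with gradient in the compact set
$\nabla v(M_*)$. The functions $v_1$ and $v_2$ are bounded on
$\Pi'\times\Theta$ and $O'\times\Theta$, so $|u|\le C\rho^{|\alpha|}$ on
$S_\alpha\D$. Hence $u$ is continuous. Splitting a segment at its first and
last points in $\Gamma$ shows that $u$ is Lipschitz.

Take two disjoint closed discs $b,b'\subset\Pi$. By injectivity and
compactness, $|\nabla v_1(y,t)-\nabla v_1(y',t)|\ge c>0$ for $y\in b$,
$y'\in b'$ and $t\in\Theta$. So $|\nabla u(x)-\nabla u(x')|\ge c$ on each of
the disjoint sets $S_\alpha b\times S_\alpha b'$. Every neighbourhood of a
point of $\Gamma$ contains some $S_\alpha\D$, so $\nabla u$ has no limit
there. Moreover, these sets contribute at least
$c\sum_jm^j\rho^{j(2-sp)}=c\sum_j\rho^{j(2-d_0-sp)}$ to the Gagliardo integral
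of $\nabla u$. This sum is infinite if $sp\ge2-d_0$.
\end{proof}

Next we cover $M_*$ by six open sets, each lying in one chart. They are
allowed to be disconnected, which keeps $N$ independent of $d$. Consider the
triangular lattice of mesh $r=\eps/4$ in $\R^2$. The discs of radius $0.6r$
around its points cover the plane. The lattice splits into three classes, in
each of which distinct points are at distance at least $\sqrt3\,r>1.6r$.

Let $\mathcal L_1,\mathcal L_2,\mathcal L_3$ be the sets of points of these
classes at distance less than $0.6r$ from $\Pi'$. Define
$\mathcal L_4,\mathcal L_5,\mathcal L_6$ in the same way with $O'$. Fix open
sets $\Theta\subset J'\Subset J''\Subset J$ and put
\[
 W_j':=\bigcup_{a\in\mathcal L_j}B(a,0.6r)\times J',\qquad
 W_j:=\bigcup_{a\in\mathcal L_j}B(a,0.8r)\times J''.
\]
These are disjoint unions. They are relatively compact subsets of $U_1$ for
$j\le3$ and of $U_2$ for $j\ge4$, and the sets $W_j'$ cover $M_*$. On $W_j$ we
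always use the coordinates of the chart just named.

The next lemma is where the dilations are used.

\begin{lemma}\label{lem:flux}
There are an open set $M'$ with $M_*\subset M'\subset\bigcup_jW_j'$ and
$\R^2$-valued potentials $w^{j,i}$, $1\le j\le6$, $1\le i\le10$, with the
following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item Each $w^{j,i}$ vanishes on $W_j'$ and has compact support in one of the
sets $W_l'$.
\item The function $h_j:=\sum_i\det\nabla w^{j,i}$ satisfies $h_j\ge0$ on $M'$
and $h_j=2$ on $M'\setminus W_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\chi_i\in C^\infty_0(\D_{1-\eps})$, $1\le i\le m$, with disjoint
supports and $\chi_i=1$ on $S_i\D_{1+\eps}$. Let $\ell_i$ be linear functions
with $\nabla^\perp\ell_i=x_i$. Put
\[
 \zeta_1(y,t):=y-\sum_i\nabla^\perp(\chi_i\ell_i)(y),\qquad\zeta_2(y,t):=y .
\]
For $y\in O$ we have $\zeta_1(y,t)=y$ if $|y|<1$, and
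$\zeta_1(S_iy,t)=S_iy-x_i=\rho y$ if $|y|>1$. So $\zeta$ is a potential. It
does not depend on $t$, and $\dv\zeta=2$ on all of $M$.

Fix $j$. For $a\in\mathcal L_j$ the field $\zeta-(y-a)$ is divergence free on
the disc $B(a,0.8r)$, so it equals $\nabla^\perp q_a$ there for a smooth
function $q_a$. Let $\chi_a\in C^\infty_0(B(a,0.8r))$ be a nonincreasing
function of $|y-a|$ that equals $1$ on $B(a,0.7r)$. Let
$\theta\in C^\infty_0(J'')$ satisfy $0\le\theta\le1$ and $\theta=1$ near
$\overline{J'}$. The potential
\[
 \zeta^j:=\zeta-\theta(t)\sum_{a\in\mathcal L_j}
 \big[(y-a)\chi_a+\nabla^\perp(\chi_aq_a)\big]
\]
vanishes near $\overline{W_j'}$ and agrees with $\zeta$ outside a compact
subset of $W_j$. On $W_j$ we have
\[
 \dv\zeta^j=2-\theta(t)\sum_{a\in\mathcal L_j}
 \big[2\chi_a+(y-a)\cdot\nabla\chi_a\big]\ge0 .
\]

It remains to write $\dv\zeta^j$ as a sum of determinants. Take
$\theta_l\in C^\infty_0(W_l')$ with $\sum_{l=1}^6\theta_l=1$ on an open set
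$M'\supset M_*$. Then $\theta_j\zeta^j=0$. For $l\ne j$ the potential
$\theta_l\zeta^j=(\xi,\xi')$ has compact support in
$W_l'\setminus\overline{W_j'}$. Choose
$\eta\in C^\infty_0(W_l'\setminus\overline{W_j'})$ equal to $1$ near this
support. In the coordinates of $W_l$,
\[
 \dv(\theta_l\zeta^j)=\partial_1\xi+\partial_2\xi'
 =\det\nabla(\xi,\eta y_2)+\det\nabla(\eta y_1,\xi').
\]
The five indices $l\ne j$ give ten potentials $w^{j,i}$ with property (i), and
$h_j=\dv\zeta^j$ on $M'$.
\end{proof}

For each $j$ we choose two more potentials $w^{j,11}$ and $w^{j,12}$, with
values in $\mathbb C=\R^2$ and compact support in the chart of $W_j$, such
that
\[
 w^{j,11}=\tfrac12z^2,\qquad w^{j,12}=tz\qquad\text{on }W_j,
 \quad z:=y_1+\mathrm iy_2 .
\]
On $W_j$ their gradients are the matrices of complex multiplication by $z$ and
by $t$. Let $v$ be the potential formed by all the $w^{j,i}$. It has
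$6\cdot12\cdot2=144$ components.

\begin{proposition}\label{pro:rigid}
The map $\nabla v$ is an embedding of $M'$ into $\R^{144\times2}$, and
$K:=\nabla v(M_*)$ is rigid.
\end{proposition}

\begin{proof}
A matrix $Y\in\R^{144\times2}$ consists of $2\times2$ blocks $Y^{j,i}$. Put
\[
 \omega_j'(Y):=\det Y^{j,11}+\det Y^{j,12},\qquad
 \omega_j''(Y):=\sum_{i=1}^{10}\det Y^{j,i}.
\]
For $p,q\in W_j$ let $|p-q|_j$ be the Euclidean distance of their coordinates.
By the choice of $w^{j,11}$, $w^{j,12}$ and by Lemma~\ref{lem:flux}\,(i),
\begin{align}
 \label{eq:near}
 \omega_j'(\nabla v(q)-\nabla v(p))&=|q-p|_j^2&&\text{for }p,q\in W_j,\\
 \label{eq:far}
 \omega_j''(\nabla v(q)-\nabla v(p))&=h_j(q)&&\text{for }p\in W_j',\ q\in M'.
\end{align}

\emph{Proof of {\rm(R1)}.} The set $M'$ is relatively compact, so $\nabla v$
is bounded on it. Let $\omega_j:=\omega_j'+\Lambda\omega_j''$ with $\Lambda$
large. By \eqref{eq:near}, \eqref{eq:far} and Lemma~\ref{lem:flux}\,(ii), for
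$p\in W_j'\cap M'$ and $q\in M'$,
\begin{equation}\label{eq:lower}
 \omega_j(\nabla v(q)-\nabla v(p))\ge
 \begin{cases}
  |q-p|_j^2&\text{if }q\in W_j,\\
  1&\text{if }q\notin W_j .
 \end{cases}
\end{equation}
The left-hand side is at most $C|\nabla v(q)-\nabla v(p)|^2$. Hence
$\nabla v|_{M'}$ is an injective immersion with continuous inverse, and
$\mathcal M:=\nabla v(M')$ is an embedded submanifold. The right-hand side
of~\eqref{eq:lower} is at least $c|\nabla v(q)-\nabla v(p)|^2$, because
$\nabla v$ is bounded on $M'$ and Lipschitz on $W_j$ with respect to
$|\cdot|_j$. So (R1) holds with multiples of $\omega_1,\dots,\omega_6$.

\emph{Proof of {\rm(R2)}.} Let $\nu$ be as in (R2), regarded as a measure on
$M_*$. For a potential $w$ write $[w]:=\int\nabla w\,d\nu$. For any two scalar
components $a,b$ of $v$ we have
\begin{equation}\label{eq:minors}
 \int\det(\nabla a,\nabla b)\,d\nu=\det([a],[b]).
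\end{equation}
In particular $\int h_j\,d\nu=\sum_{i\le10}\det[w^{j,i}]$.

We claim that $\int h_l\,d\nu=0$ for some $l$. Suppose this fails for $l=1$.
Then there is $i\le10$ such that $w^{1,i}=(a,a')$ has linearly independent
vectors $[a]$ and $[a']$. This potential is supported in some $W_l'$. Let $b$
be any component of $w^{l,1},\dots,w^{l,10}$. It vanishes on $W_l'$, so
$\det(\nabla a,\nabla b)$ and $\det(\nabla a',\nabla b)$ vanish identically.
By~\eqref{eq:minors} the vector $[b]$ is parallel to both $[a]$ and $[a']$.
Thus $[b]=0$, and $\int h_l\,d\nu=0$ as claimed.

By Lemma~\ref{lem:flux}\,(ii) the measure $\nu$ is then concentrated on $W_l$.
Now \eqref{eq:double} for $\omega_l'$ and~\eqref{eq:near} give
$\iint|q-p|_l^2\,d\nu(p)\,d\nu(q)=0$. So $\nu$ is a Dirac mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $u_0:\D\to\R^{144}$ be the map that Lemma~\ref{lem:unfold} associates with
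the potential $v$ of Proposition~\ref{pro:rigid}. Regard $K$ as a subset of
$\RNn$ by adding zero rows and columns, and choose $A_0$ with
$K+A_0\subset\{Y_{11}>1\}$. The set $K+A_0$ is rigid. Define
\[
 u(x):=(u_0(x_1,x_2),0)+A_0x,\qquad S:=\Gamma\times(0,1)^{n-2}.
\]
Then $\dim_{\mathcal H}S=d_0+n-2=d$, and $\nabla u\in K+A_0$ on
$\Omega\setminus S$. In particular $|\nabla u|\ge1$ a.e. Assertion (a) follows
from Lemma~\ref{lem:unfold}, since a function of $(x_1,x_2)$ belongs to
$W^{s,p}_\loc(\Omega)$ only if it belongs to $W^{s,p}_\loc(\D)$.

Let $f$ and $\ell$ be given by Theorem~\ref{thm:well} for the set $K+A_0$. For
every $w\in W^{1,\phi}_0(\Omega,\R^N)$,
\[
 \int_\Omega f(\nabla u+\nabla w)\,dx
 \ge-\int_\Omega\ell(\nabla u+\nabla w)\,dx
 =-\int_\Omega\ell(\nabla u)\,dx
 =\int_\Omega f(\nabla u)\,dx .
\]
This proves (b) and (c).
\end{proof}

\end{document}
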